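\documentclass[a4paper,10pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\title{On the smallest point sets in the dual code of points and hyperplanes of $PG(n,p)$: the cylinder conjecture and a conjecture of R\'edei}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
In this paper, we determine the smallest point sets of $PG(n,p)$, $p$ prime, whose incidence vector lies in the dual of the code of points and hyperplanes. They are the cylinders, i.e., the unions of $p$ concurrent lines with the common point removed. For $n=3$, this proves the strong cylinder conjecture of Ball, which was known for $p\leq 7$. We also prove its generalisation by Kurz and Mattheus over every prime field.

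We then give a sharp lower bound on the number of directions determined by at most $p$ points spanning $AG(n,p)$. Together, these results prove R\'edei's conjecture of 1970 on the factorisations of the elementary abelian group of order $p^3$.
\end{abstract}

\section{Introduction}
Throughout, $p$ is a prime, $PG(n,p)$ and $AG(n,p)$ are the projective and the affine space of dimension $n$ over $\F_p$, and $\theta_n=(p^{n+1}-1)/(p-1)$. We write $C$ for the $p$-ary code spanned by the hyperplanes of $PG(n,p)$, and $C^\bot$ for its dual.

Lavrauw, Storme and Van de Voorde \cite{LSV} showed that a codeword of $C$ of small weight is a scalar multiple of the incidence vector of a point set. For the dual code, they obtained the following.

\begin{theorem}\cite{LSV}
The minimum weight of $C^\bot$ is $2p$, and the support of a codeword of this weight lies in a plane.
\end{theorem}

For odd $p$, these codewords are not constant on their support. This leaves the question which point sets are the smallest ones in $C^\bot$, that is, the smallest non-empty sets meeting every hyperplane in $0\pmod p$ points. A \emph{cylinder} is a set $(\ell_1\cup\dots\cup\ell_p)\setminus\{V\}$, where $\ell_1,\dots,\ell_p$ are distinct lines through a point $V$. It has $p^2$ points and lies in $C^\bot$. A cylinder in $AG(3,p)$ is a union of $p$ parallel lines. In 2008, Ball made the following conjecture, known as the strong cylinder conjecture.

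\begin{conjecture}\cite{Ball}\label{c1}
A set of $p^2$ points in $AG(3,p)$ which meets every plane in $0\pmod p$ points is a cylinder.
\end{conjecture}

It arose from the direction problem. A set in $AG(n,p)$ \emph{determines} a direction if some line with that direction contains two of its points. In the plane, there is the following theorem of R\'edei and Megyesi ($m=p$) and Sz\H{o}nyi ($m<p$).

\begin{theorem}\cite{Redei,Szonyi}\label{RM}
A non-collinear set of $m\leq p$ points in $AG(2,p)$ determines at least $(m+3)/2$ directions.
\end{theorem}

The weak cylinder conjecture \cite{Ball} asserts that a set of $p^2$ points in $AG(3,p)$ with at least $p$ non-determined directions is a cylinder. It follows from Conjecture \ref{c1}. De Beule, Demeyer, Mattheus and Sziklai \cite{DDMS} proved a relaxed version of it for $p\leq13$. The best result on Conjecture \ref{c1} that we know of is due to Kurz and Mattheus.

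\begin{theorem}\cite{KM}
Conjecture \ref{c1} holds for $p\leq 7$.
\end{theorem}

These authors also extended the conjecture to sets of $q^{r+1}$ points in $PG(n,q)$ meeting every hyperplane in $0\pmod{q^r}$ points, and showed that this extension can fail when $q$ is not prime. Recently, Kiss, Mark\'o, Nagy and Somlai \cite{KMNS} studied which multisets in $C^\bot$ are linear combinations of cylinders.

Theorem \ref{RM} is closely tied to factorisations of groups. We write $G=A\oplus B$ if every element of the abelian group $G$ is uniquely of the form $a+b$ with $a\in A$, $b\in B$. R\'edei proposed the following in 1970. It has been verified for $p\leq 13$ \cite{SW,Szabo}.

\begin{conjecture}\cite{Redei}\label{c2}
If $\F_p^3=A\oplus B$ and $0\in A\cap B$, then $A$ or $B$ lies in a proper subgroup.
\end{conjecture}

We prove both conjectures for all primes. Section \ref{s2} contains some lemmas on multisets. Conjecture \ref{c1} is proved in Section \ref{s3} (Theorem \ref{three}). In Section \ref{s4}, we show that the smallest point sets in $C^\bot$ are cylinders in every dimension (Theorem \ref{alln}), and we deduce the conjecture of Kurz and Mattheus for $q=p$ (Theorem \ref{allr}). In Section \ref{s5}, we extend Theorem \ref{RM} to all dimensions (Theorem \ref{dir}) and prove Conjecture \ref{c2} (Theorem \ref{redei}).

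The proof of Conjecture \ref{c1} studies the planes that miss the set. Their equations $L_\nu$ can be scaled so that $\sum_\nu 1/L_\nu$ is a quotient of products of linear forms. Differentiating this identity gives a Cayley--Bacharach relation. If the set is not a cylinder, this relation forces most pairs of these planes to meet in a line lying on no third one. A positivity argument shows that this cannot happen.

The weight function on planes that we use, and the configuration formed by the missing planes, go back to earlier work on the conjecture; see \cite{BMM,DDMS,KM}. Blokhuis, Marino and Mazzocca \cite{BMM} treated the planar configurations in which the missing planes form an arc, by scaling coordinates in the manner of Segre. Lemma \ref{pf} provides such a scaling in general. Lemma \ref{planar} combines an estimate of the type found by Ellia and Peskine \cite{EP} with the bound of St\"ohr and Voloch \cite{SV}.

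\section{Multisets in the dual code and their vertices}\label{s2}
A multiset $S$ assigns a non-negative integer $S(P)$ to each point $P$. The \emph{weight} $S(X)$ of a subspace $X$ is the sum of the multiplicities of its points, and $|S|$ is the weight of the whole space. A subspace of weight $0$ is \emph{empty}, and an empty point is a \emph{hole}. We call $S$ \emph{divisible} if $p$ divides the weight of every hyperplane. Summing over all hyperplanes shows that $p$ then divides $|S|$.

The \emph{projection} of $S$ from a hole $V$ is the multiset in the quotient space in which each line through $V$ has its weight as multiplicity. It is divisible if $S$ is.

\begin{definition}
A hole $V$ is a \emph{vertex} of $S$ if $p$ divides the weight of every line through $V$.
\end{definition}

So a set of $p^2$ points is a cylinder if and only if it has a vertex. We will often use that a form of degree at most $p-1$ which vanishes at all $\F_p$-points of a subspace vanishes identically on that subspace.

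\begin{lemma}\label{lines}
If a divisible multiset $S$ in $PG(2,p)$ has at least $p$ empty lines, then all its multiplicities are divisible by $p$.
\end{lemma}
\begin{proof}
Put $|S|=pu$ and $w_\ell=S(\ell)/p$, and let $L_\ell=0$ be an equation of the line $\ell$. Then $\sum_\ell w_\ell=u(p+1)$ and $\sum_{\ell\ni P}w_\ell=u+S(P)$. So the form $\sum_\ell w_\ell L_\ell^{p-1}$ takes the value $-S(P)\pmod p$ at $P$. It has degree $p-1$ and vanishes on $p$ lines, hence it is zero.
\end{proof}

\begin{lemma}\label{small}
If $S$ is a divisible multiset in $PG(n,p)$ with $|S|<p^2$, then all its multiplicities are divisible by $p$. In particular, a non-empty point set in $C^\bot$ has at least $p^2$ points.
\end{lemma}
\begin{proof}
This is clear for $n=1$. For $n=2$, at most $\sum_\ell w_\ell\leq p^2-1$ lines are non-empty, so Lemma \ref{lines} applies. Let $n\geq3$. By induction, every hole is a vertex. If $p\nmid S(P)$, then every line through $P$ must contain a second point of positive multiplicity. Hence $|S|>\theta_{n-1}>p^2$, a contradiction.
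\end{proof}

\begin{lemma}\label{heavy}
Let $S$ be a divisible multiset with $|S|=p^2$. Then every hole on a line $\ell$ of weight at least $p$ is a vertex.
\end{lemma}
\begin{proof}
Project $S$ from the hole, lower the multiplicity of the image of $\ell$ by $p$, and apply Lemma \ref{small}.
\end{proof}

\section{Sets of $p^2$ points in the dual code of points and planes of $PG(3,p)$}\label{s3}
For the step from dimension $3$ to dimension $4$, we need to allow a few multiple points. The \emph{excess} of a multiset $S$ is $\varepsilon(S)=\sum_P\binom{S(P)}{2}$. In this section, $p$ is odd and $S$ is a divisible multiset in $PG(3,p)$ with
$$|S|=p^2,\qquad \varepsilon(S)\leq (p-3)/2 .$$
For a plane $\pi$, put
$$g(\pi)=S(\pi)/p-1 .$$
The empty planes are those with $g=-1$. We denote the set of empty planes by $\cN$, and put $N=|\cN|$. A plane is \emph{rich} if $g(\pi)\geq1$.

\begin{lemma}\label{count}
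For every line $\ell$ and every point $P$,
\begin{equation}\label{sums}
\sum_{\pi\supset\ell}g(\pi)=S(\ell)-1,\qquad \sum_{\pi\ni P}g(\pi)=pS(P)-1,\qquad \sum_\pi g(\pi)=-1 .
\end{equation}
Moreover, there is a rich plane, and
\begin{equation}\label{Nbound}
N=1+\sum_{\pi\ {\rm rich}}g(\pi)\leq\frac{p^2-1}{2}-\sum_{\pi\ {\rm rich}}\binom{g(\pi)}{2}.
\end{equation}
\end{lemma}
\begin{proof}
The weights of the planes in the three sums add up to $p^2+pS(\ell)$, $p^2(p+1)+p^2S(P)$ and $p^2\theta_2$, respectively. This gives (\ref{sums}) and the equality in (\ref{Nbound}). Next,
$$p\sum_\pi g(\pi)(g(\pi)+1)=\sum_\pi g(\pi)S(\pi)=\sum_PS(P)(pS(P)-1),$$
so $\sum g(g+1)=p^2-p+2\varepsilon(S)$. This number is positive and at most $p^2-3$. Only rich planes contribute to it, and $g(g+1)=2g+2\binom g2$.
\end{proof}

For each plane $\pi$, let $L_\pi\in\F_p[X_0,\dots,X_3]$ be a linear form defining it.

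\begin{lemma}\label{pf}
The forms $L_\nu$, $\nu\in\cN$, can be scaled in such a way that
\begin{equation}\label{global}
\sum_{\nu\in\cN}\frac1{L_\nu}=\kappa\prod_\pi L_\pi^{g(\pi)}
\end{equation}
for some $\kappa\in\F_p^\star$. With this scaling, for every empty line $\ell$ there is a $\kappa_\ell\in\F_p^\star$ such that
\begin{equation}\label{local}
\sum_{\nu\in\cN,\ \nu\supset\ell}\frac1{L_\nu}=\kappa_\ell\prod_{\pi\supset\ell}L_\pi^{g(\pi)} .
\end{equation}
\end{lemma}
\begin{proof}
The rational function $F=\prod_\pi L_\pi^{g(\pi)}$ is homogeneous of degree $-1$, with denominator $\prod_{\nu\in\cN}L_\nu$. Fix $\nu\in\cN$ and restrict $L_\nu F$ to $\nu$. Every line $\ell\subset\nu$ is empty. The other planes through $\ell$ restrict to proportional forms on $\nu$, and by (\ref{sums}) their exponents add up to $0$. So the restriction is a constant $c_\nu\in\F_p^\star$. Hence
$$\Big(F-\sum_{\nu\in\cN}\frac{c_\nu}{L_\nu}\Big)\prod_{\nu\in\cN}L_\nu$$
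is a form of degree $N-1$ which is divisible by all $N$ forms $L_\nu$. So it is zero, and replacing $L_\nu$ by $L_\nu/c_\nu$ gives (\ref{global}).

Choose coordinates such that $\ell$ is the line $X_2=X_3=0$. Substitute $(X_0,X_1,\lambda X_2,\lambda X_3)$ in (\ref{global}), multiply by $\lambda$, and put $\lambda=0$. Since $\sum_{\pi\supset\ell}g(\pi)=-1$, we obtain (\ref{local}) with a non-zero rational function of $X_0,X_1$ in place of $\kappa_\ell$. The other terms involve only $X_2,X_3$, so this function is constant.
\end{proof}

We keep this scaling for the rest of the section.

\begin{lemma}\label{power}
We have $\sum_{\nu\in\cN}L_\nu^{p-2}=0$.
\end{lemma}
\begin{proof}
The derivation $D=\sum_iX_i^p\,\partial/\partial X_i$ maps every linear form $L$ over $\F_p$ to $L^p$. Let $F$ be the function (\ref{global}). The product formula gives $DF/F=\sum_\pi g(\pi)L_\pi^{p-1}$. By (\ref{sums}), this form takes the value $-1-(pS(P)-1)\equiv0$ at every point $P$, so it is zero. The sum formula gives $DF=-\sum_\nu L_\nu^{p-2}$.
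\end{proof}

\begin{definition}
Let $E$ be a non-empty set of points of $PG(2,p)$, with fixed coordinate vectors. We call $E$ \emph{$k$-balanced} if there are elements $\rho_e\in\F_p^\star$ such that $\sum_{e\in E}\rho_e\phi(e)=0$ for every form $\phi$ of degree $k$.
\end{definition}

For a rich plane $\pi$, let $E_\pi$ be the set of empty lines in $\pi$, viewed as a point set in the dual plane of $\pi$. It is non-empty, since every empty plane meets $\pi$ in an empty line.

\begin{lemma}\label{bal}
If $g(\pi)=t$ with $1\leq t\leq p-2$, then $E_\pi$ is $(p-2-t)$-balanced.
\end{lemma}
\begin{proof}
Put $k=p-2-t$ and let $\pi$ be the plane $X_3=0$. For $e\in E_\pi$, fix an equation $M_e(X_0,X_1,X_2)=0$ of $e$ in $\pi$. An empty plane $\nu$ through $e$ has $L_\nu=s_\nu M_e+z_\nu X_3$, with $s_\nu\in\F_p^\star$. Since $\binom{p-2}{t}\neq0$ and $s_\nu^k=s_\nu^{-t-1}$, the coefficient of $X_3^t$ in Lemma \ref{power} gives
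$$\sum_{e\in E_\pi}\rho_eM_e^k=0,\qquad\mbox{where }\ \rho_e=\sum_{\nu\in\cN,\ \nu\supset e}z_\nu^t\,s_\nu^{-t-1}.$$
As $k<p$, no multinomial coefficient of degree $k$ vanishes. Hence $\sum_e\rho_e\phi(e)=0$ for every form $\phi$ of degree $k$ in the coefficients of $M_e$.

It remains to show that $\rho_e\neq0$. Expand (\ref{local}), for the line $e$, in powers of $X_3$. On the left, the coefficient of $X_3^t$ is $(-1)^t\rho_eM_e^{-t-1}$. The right hand side has order exactly $t$ in $X_3$. So $\rho_e\neq0$.
\end{proof}

To bound the size of a balanced set, we need two known results.

\begin{theorem}\label{SVthm}\cite{SV}
A plane curve of degree $\delta$, $2\leq\delta<p$, which is defined and irreducible over $\F_p$, has at most $\delta(p+\delta-1)/2$ points in $PG(2,p)$.
\end{theorem}

This is the St\"ohr--Voloch bound, which applies because a non-linear curve of degree less than $p$ is Frobenius classical. If the curve is not absolutely irreducible, B\'ezout's theorem gives the better bound $\delta^2/4$.

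\begin{theorem}\label{CI} {\rm (see \cite{EGH})}
Any set of common zeros of two coprime ternary forms, of degrees $b$ and $c$, imposes independent conditions on the forms of degree $k$, for all $k\geq b+c-2$.
\end{theorem}

\begin{lemma}\label{planar}
Let $p\geq5$ and $3\leq s\leq p$. Let $E$ be an $(s-3)$-balanced set in $PG(2,p)$ with at most $(s+1)/2$ points on every line. Then
$$|E|\geq(2s-p+1)(s+p-1)/9 .$$
\end{lemma}
\begin{proof}
Put $\delta_0=(2s-p+1)/3$. We have to show that $|E|\geq\delta_0(s-\delta_0)$.

For a point set $Y$, let $H_Y(j)$ be the dimension of the space of restrictions to $Y$ of the forms of degree $j$. If $Y$ is $k$-balanced, then the spaces for the degrees $j$ and $k-j$ are orthogonal for the non-degenerate form $\sum\rho_ex_ey_e$. Hence
\begin{equation}\label{CB}
|Y|\geq H_Y(j)+H_Y(k-j)\qquad(0\leq j\leq k).
\end{equation}
Let $\Phi$ be a non-zero form over $\F_p$ of least degree $\delta$ that vanishes on $E$.

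Case 1: $\delta>(s-2)/2$. Apply (\ref{CB}) to $E$, with $k=s-3$ and $j=\lfloor k/2\rfloor$. Both $j$ and $k-j$ are less than $\delta$, so
$$|E|\geq\binom{j+2}2+\binom{k-j+2}2\geq\frac{s^2-1}{4}.$$
This is at least $\delta_0(s-\delta_0)$, since $s-2\delta_0=(2p-2-s)/3\geq1$.

Case 2: $\delta\leq(s-2)/2$. By minimality, $\Phi$ is a product of distinct irreducible forms $\Phi_i$ over $\F_p$, of degrees $\delta_i$. Let $E_i$ be the set of points of $E$ at which $\Phi_i$ is the only factor that vanishes. No non-zero form of degree less than $\delta_i$ vanishes on $E_i$, since it could replace $\Phi_i$ in $\Phi$. So $E_i\neq\emptyset$ and $H_{E_i}(\delta_i-1)=\binom{\delta_i+1}2$. The coefficients $\rho_e\cdot(\Phi/\Phi_i)(e)$ show that $E_i$ is $k_i$-balanced, where $k_i=s-3-\delta+\delta_i$.

Every form of degree $s-\delta-2$ vanishing on $E_i$ is a multiple of $\Phi_i$. Otherwise, Theorem \ref{CI} would show that $E_i$ imposes independent conditions in degree $k_i$. Hence
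$$H_{E_i}(s-\delta-2)=\binom{s-\delta}2-\binom{s-\delta-\delta_i}2=\delta_i(s-\delta)-\binom{\delta_i+1}2 ,$$
and (\ref{CB}) gives $|E_i|\geq\delta_i(s-\delta)$. The sets $E_i$ are disjoint, so $|E|\geq\delta(s-\delta)$.

Since $s-\delta>(s+1)/2$, no $\Phi_i$ is linear. Theorem \ref{SVthm} now gives $s-\delta\leq(p+\delta_i-1)/2\leq(p+\delta-1)/2$, that is, $\delta\geq\delta_0$. As $\delta<s/2$, we get $\delta(s-\delta)\geq\delta_0(s-\delta_0)$.
\end{proof}

\begin{lemma}\label{rich}
If $S$ has no vertex, then every rich plane $\pi$ has $g(\pi)=1$ and $|E_\pi|\geq(p+1)(2p-1)/9$.
\end{lemma}
\begin{proof}
By Lemma \ref{lines}, applied to a projection of $S$, every point lies on at most $p-1$ empty planes. Put $t=g(\pi)$. By (\ref{sums}), every line of $E_\pi$ lies on at least $t+1$ empty planes, and distinct lines of $E_\pi$ lie on distinct empty planes. So $N\geq(t+1)|E_\pi|$, and every point of $\pi$ lies on at most $(p-1)/(t+1)$ lines of $E_\pi$.

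In particular $t\leq p-2$, so $E_\pi$ is balanced by Lemma \ref{bal}, and therefore $|E_\pi|\geq2$. Two lines of $E_\pi$ meet, so $2(t+1)\leq p-1$. Thus $1\leq t\leq(p-3)/2$ and $p\geq5$.

Put $s=p+1-t$. Then $(t+1)(s+1)=p+2+t(p+1-t)\geq2p+2$, so $(p-1)/(t+1)\leq(s+1)/2$. Lemma \ref{planar} gives
$$|E_\pi|\geq(p+3-2t)(2p-t)/9 .$$
For $t=1$, this is the stated bound.

Suppose that $t\geq2$. Then $p\geq7$, and (\ref{Nbound}) gives
$$\frac{p^2-3}2\geq N\geq\varphi(t),\qquad\mbox{where }\ \varphi(t)=\frac{(t+1)(p+3-2t)(2p-t)}9 .$$
The function $\varphi$ is log-concave on $[2,(p-3)/2]$, so its minimum is attained at an endpoint. The values there are $2(p-1)^2/3$ and $(p^2-1)/2$. Both exceed $(p^2-3)/2$ when $p\geq7$, a contradiction.
\end{proof}

\begin{lemma}\label{vertex}
The multiset $S$ has a vertex.
\end{lemma}
\begin{proof}
Suppose not. By Lemma \ref{rich}, $g$ takes only the values $-1,0,1$. So there are $N-1\geq1$ rich planes, and a line on exactly $a\geq1$ empty planes lies on exactly $a-1$ rich planes. Write $g(L)$ for the value of $g$ at the plane $L=0$. For distinct $\nu,\mu\in\cN$, put
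$$\sigma(\nu,\mu)=g(L_\nu+L_\mu)-g(L_\nu-L_\mu).$$
We estimate the sum $\Sigma$ of $\sigma$ over all $N(N-1)$ ordered pairs in two ways.

Fix a coordinate vector of a point $P$ with $S(P)>0$, and let $n_x$ be the number of $\nu\in\cN$ with $L_\nu(P)=x$. Then $n_0=0$ and $\sum_xn_xn_{-x}\leq\sum_xn_x^2$. Multiplying by $S(P)$ and summing over $P$ gives
$$\sum_{\nu\neq\mu}p\,\big(1+g(L_\nu+L_\mu)\big)\leq Np^2+\sum_{\nu\neq\mu}p\,\big(1+g(L_\nu-L_\mu)\big).$$
Hence $\Sigma\leq Np$.

If $\nu$ and $\mu$ are the only empty planes through the line $\nu\cap\mu$, then the left hand side of (\ref{local}) is $(L_\nu+L_\mu)/(L_\nu L_\mu)$. So $g(L_\nu+L_\mu)=1$, $g(L_\nu-L_\mu)=0$, and $\sigma(\nu,\mu)=1$. For the remaining pairs, say $X$ in number, we have $\sigma\geq-2$. Thus $\Sigma\geq N(N-1)-3X$.

Let $\tau_a$, $a\geq1$, be the number of lines on exactly $a$ empty planes, and put $\beta=(p+1)(2p-1)/9$. Counting pairs of empty planes, and empty lines in rich planes, we find
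$$\sum_aa(a-1)\tau_a=N(N-1),\qquad\sum_a(a-1)\tau_a=\sum_{\pi\ {\rm rich}}|E_\pi|\geq(N-1)\beta .$$
Since $a\leq3(a-2)$ for $a\geq3$, it follows that
$$X=\sum_{a\geq3}a(a-1)\tau_a\leq3\sum_a(a-1)(a-2)\tau_a\leq3(N-1)(N-2\beta).$$
Therefore $\Sigma\geq(N-1)(18\beta-8N)$. Now $18\beta=4p^2+2p-2$, and $8N\leq4p^2-4$ by (\ref{Nbound}). So $\Sigma\geq(N-1)(2p+2)>Np$, a contradiction.
\end{proof}

\begin{theorem}\label{three}
Let $p$ be an odd prime, and let $S$ be a divisible multiset in $PG(3,p)$ with $|S|=p^2$ and $\varepsilon(S)\leq(p-3)/2$. Then $S$ is a set, and it is a cylinder.
\end{theorem}
\begin{proof}
Let $V$ be a vertex, which exists by Lemma \ref{vertex}. A line through $V$ of weight at least $2p$ would contribute at least $p$ to the excess. So every line through $V$ has weight $0$ or $p$.

Suppose that one of them, $\ell$, contains a multiple point. Then $\ell$ contains a second hole $V'$, which is a vertex by Lemma \ref{heavy}. Take a plane through $\ell$ with weight $pu>0$ outside $\ell$, so that $1\leq u\leq p-1$. This weight is carried by $u$ lines through $V$, and by at most $u$ lines through $V'$. So each of the former lines has its weight $p$ on at most $u$ points. Hence $\varepsilon(S)\geq u(p-u)\geq p-1$, a contradiction. So $S$ is a set with a vertex.
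\end{proof}

For $p=2$, a divisible set of four points in $PG(n,2)$ consists of four vectors with sum zero. It is an affine plane, and hence a cylinder. Together with Theorem \ref{three}, this gives the following.

\begin{corollary}\label{strong}
Conjecture \ref{c1} holds for every prime $p$.
\end{corollary}

\section{The smallest point sets in the dual code of points and hyperplanes of $PG(n,p)$}\label{s4}
We now pass to arbitrary dimension by projection.

\begin{theorem}\label{alln}
Let $p$ be a prime and $n\geq2$. The smallest non-empty point sets of $PG(n,p)$ meeting every hyperplane in $0\pmod p$ points have $p^2$ points, and they are exactly the cylinders.
\end{theorem}
\begin{proof}
By Lemma \ref{small}, it suffices to show that a divisible set $S$ of $p^2$ points is a cylinder. We may assume that $p$ is odd. If $S$ spans a space of dimension at most $3$, we use Theorem \ref{three}. So suppose that $S$ spans $PG(n,p)$, $n\geq4$, and use induction on $n$.

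Each pair of points of $S$ is collinear with at most $p-1$ holes. So the average excess of the projection of $S$ from a hole is at most
$$\binom{p^2}2\frac{p-1}{\theta_n-p^2}.$$
This is less than $1$ if $n\geq5$. If $n=4$, it equals $p^2(p-1)^2/(2(p^3+1))<(p-1)/2$. By induction in the first case, and by Theorem \ref{three} in the second, some projection of $S$ is a cylinder. So there are an empty line $\ell_0$ and planes $\Pi_1,\dots,\Pi_p$ through $\ell_0$ such that each $S_i=S\cap\Pi_i$ has $p$ points. If some $S_i$ is collinear, then $S$ has a vertex by Lemma \ref{heavy}. Suppose that no $S_i$ is collinear.

Take $i\neq j$, and let $u+1$ be the number of planes $\Pi_k$ in the solid $\Delta=\langle\Pi_i,\Pi_j\rangle$. Then $\Delta\setminus\Pi_i$ contains $pu$ points of $S$, and $u\leq p-1$. We claim that $3u\geq p+1$.

Choose a point $Y\in\ell_0$ on a secant to $S_i$. Let $r_i$ and $r_j$ be the numbers of lines through $Y$ that meet $S_i$ and $S_j$, respectively, so that $r_i\leq p-1$. There are $p+1-r_i\geq2$ empty lines $e'$ through $Y$ in $\Pi_i$. In the projection from $Y$, they become holes on a line of weight $p$. By Lemma \ref{heavy}, every plane through such a line $e'$ contains a multiple of $p$ points of $S$.

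Take $e'\neq\ell_0$. The points of $S$ in $\Delta\setminus\Pi_i$ lie in at most $u$ planes through $e'$, and each of these meets $\Pi_j$ in a line through $Y$. So $r_j\leq u<p$. Hence $Y$ also lies on a secant to $S_j$, and by symmetry $r_i\leq u$.

Since $S_j$ is not collinear, some line $e$ through $Y$ contains at least one and at most $p/2$ points of $S_j$. Each of the $p+1-r_i$ planes $\langle e,e'\rangle$ contains at least $p$ points of $S$, all in $\Delta\setminus\Pi_i$, and these planes meet pairwise in $e$. So $pu\geq(p+1-r_i)p/2\geq(p+1-u)p/2$, which proves the claim.

In the quotient space by $\ell_0$, the planes $\Pi_i$ are $p$ points. They are not collinear, since $n\geq4$. By the claim, a line through two of them contains at least $1+(p+1)/3$ of them, and hence at least three. A point off such a line is therefore on at least three such lines. This gives $p\geq1+(p+1)$, a contradiction.
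\end{proof}

The next theorem is the conjecture of Kurz and Mattheus for prime fields. They showed in \cite{KM} that it reduces to the case $r=1$; we include a short proof of this step.

\begin{theorem}\label{allr}
Let $p$ be a prime and $r\geq1$. Let $S$ be a set of $p^{r+1}$ points in $PG(n,p)$ meeting every hyperplane in $0\pmod{p^r}$ points. Then $S=(\Pi_1\cup\dots\cup\Pi_p)\setminus\Omega$, where $\Omega$ is a subspace of dimension $r-1$ and the $\Pi_i$ are distinct $r$-dimensional subspaces through $\Omega$.
\end{theorem}
\begin{proof}
We first show by induction on $r$ that $S$ has a $p$-secant, and that the hole on any $p$-secant is a vertex. For $r=1$, this follows from Theorem \ref{alln} and Lemma \ref{heavy}. Let $r\geq2$.

Summing over the hyperplanes through a subspace of codimension $2$ shows that its weight is divisible by $p^{r-1}$. So a hyperplane section with exactly $p^r$ points satisfies the hypothesis for $r-1$. The average weight of a hyperplane is less than $p^r$, so some hyperplane is empty, and every plane contains at most $p^2$ points of $S$. The hyperplanes through a given non-empty plane have average weight less than $p^2+p^r\leq2p^r$. So one of them has weight exactly $p^r$.

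By induction, $S$ has a $p$-secant. Let $V$ be the hole on a $p$-secant $\ell$, and let $\ell'$ be another line through $V$. Applying the induction hypothesis in a hyperplane of weight $p^r$ through $\langle\ell,\ell'\rangle$, we see that $p$ divides $S(\ell')$. So $V$ is a vertex.

For $r\geq2$, the projection of $S$ from $V$ is $p$ times a set that satisfies the hypothesis for $r-1$. The theorem follows by induction on $r$.
\end{proof}

\section{Directions in $AG(n,p)$ and factorisations of $\F_p^3$}\label{s5}
We first derive the weak cylinder conjecture. The reduction to Conjecture \ref{c1} is due to Ball \cite{Ball}.

\begin{corollary}\label{weak}
A set $S$ of $p^2$ points in $AG(3,p)$ with at least $p$ non-determined directions is a union of $p$ parallel lines.
\end{corollary}
\begin{proof}
If the direction $u$ is not determined, then every plane parallel to $u$ contains exactly $p$ points of $S$. So for $1\leq j\leq p-1$, the form $\sum_{x\in S}(x\cdot\xi)^j$ in $\xi$ vanishes on the line $u\cdot\xi=0$. As there are at least $p$ such lines, this form is zero. The plane $x\cdot\xi=c$ therefore contains $\sum_{x\in S}\big(1-(x\cdot\xi-c)^{p-1}\big)\equiv0\pmod p$ points of $S$, and Corollary \ref{strong} applies.
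\end{proof}

For Conjecture \ref{c2}, we also need to know that $p$ points spanning $AG(3,p)$ determine at least $p$ directions. We prove a sharp bound in every dimension. For $n=2$, it is Theorem \ref{RM}.

\begin{theorem}\label{dir}
Let $A$ be a set of $m\leq p$ points in $AG(n,p)$, $n\geq2$, not contained in a hyperplane. Then $A$ determines at least $n+(n-1)(m-1)/2$ directions.
\end{theorem}
\begin{proof}
Let $K=\F_p(\xi_1,\dots,\xi_n)$, with indeterminates $\xi_i$, and put $t(a)=a\cdot\xi$ for $a\in A$. The values $t(a)$ are distinct. So every function $A\to K$ equals $h(t)$ for a unique $h\in K[T]$ of degree less than $m$. We call $\deg h$ the degree of the function.

The $K$-space $W$ spanned by $1$ and the coordinate functions $a_1,\dots,a_n$ has dimension $n+1$, and it contains $1$ and $t$. So its non-zero elements have exactly $n+1$ different degrees, say $0<1<e_1<\dots<e_{n-1}$.

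We claim that $e_i+e_j-1$ is either one of these degrees or at least $m$. Take $x=h_1(t)$ and $y=h_2(t)$ in $W$, of degrees $e_i$ and $e_j$. After subtracting a constant, $x(a)=a\cdot\eta$ with $\eta\in K^n$. The derivation $\partial=\sum_k\eta_k\,\partial/\partial\xi_k$ of $K$, applied to the values of a function, maps $W$ into $W$ and $t$ to $x$. So $W$ contains
$$\partial y=h_2^\partial(t)+h_2'(t)h_1(t),$$
where $h_2^\partial$ is obtained by applying $\partial$ to the coefficients of $h_2$. Since $e_j<p$ and $e_i\geq2$, the polynomial $h_2^\partial+h_2'h_1$ has degree exactly $e_i+e_j-1$. This proves the claim.

The $n-i$ numbers $e_i+e_j-1$, $1\leq j\leq n-i$, exceed $e_i$, while only $n-1-i$ degrees of $W$ do. By the claim, $e_i+e_{n-i}\geq m+1$. Summing over $i$ gives
\begin{equation}\label{esum}
e_1+\dots+e_{n-1}\geq(n-1)(m+1)/2 .
\end{equation}

Consider the $m\times m$ matrix with rows indexed by $A$ whose columns are the functions $1,a_1,\dots,a_n$, and $t^k$ for $k\in\{2,\dots,m-1\}\setminus\{e_1,\dots,e_{n-1}\}$. Every degree less than $m$ occurs in the span of the columns. So the determinant $\Delta$ is a non-zero form in $\xi$, and its degree is $\binom m2-1-\sum e_i$.

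Let $u$ be a direction determined by exactly $\mu_u\geq1$ unordered pairs of points of $A$. We show that $(u\cdot\xi)^{\mu_u-1}$ divides $\Delta$. After a linear change of coordinates, $u=(1,0,\dots,0)$. Multiply the column $a_1$ by $\xi_1$. On a fixed line with direction $u$, every column is now a polynomial in $\xi_1a_1$ with coefficients in $\F_p[\xi]$. If this line contains $c$ points of $A$, then taking divided differences of the corresponding $c$ rows extracts the factor $\xi_1^{c(c-1)/2}$. So $\xi_1^{\mu_u}$ divides $\xi_1\Delta$, as required.

Let $d$ be the number of determined directions. The forms $u\cdot\xi$ are pairwise coprime, and $\sum_u\mu_u=\binom m2$. So $\binom m2-d\leq\deg\Delta$, that is, $d\geq1+\sum e_i$. The theorem now follows from (\ref{esum}).
\end{proof}

\begin{remark}
The bound is attained. Let $H$ be a subgroup of $\F_p^\star$ with $n|H|<p$, and let $A$ consist of the origin and a copy of $H$ on each coordinate axis. Then $m=1+n|H|$, and $A$ determines $n+\binom n2|H|$ directions.
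\end{remark}

The next lemma is well known.

\begin{lemma}\label{dil}
If $\F_p^n=A\oplus B$, then no direction is determined by both $A$ and $B$.
\end{lemma}
\begin{proof}
For a character $\chi$, write $\chi(A)=\sum_{a\in A}\chi(a)$. If $\chi$ is non-trivial, then $\chi(A)\chi(B)=0$. For $k\in\F_p^\star$, the number $\chi(kA)$ is a Galois conjugate of $\chi(A)$, so $\chi(kA)\chi(B)=0$ as well. By Fourier inversion, $\F_p^n=kA\oplus B$. So $k(a-a')=b-b'$ implies that $a=a'$.
\end{proof}

\begin{theorem}\label{redei}
Let $\F_p^3=A\oplus B$, with $0\in A\cap B$ and $|A|=p$. Then $A$ lies in a proper subgroup, or $B$ is a subgroup. In particular, Conjecture \ref{c2} holds for every prime $p$.
\end{theorem}
\begin{proof}
Suppose that $A$ generates $\F_p^3$. By Theorem \ref{dir}, $A$ determines at least $p+2$ directions, and by Lemma \ref{dil}, $B$ determines none of them. By Corollary \ref{weak}, $B$ is a union of cosets of a subgroup $U$ of order $p$.

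The images $\bar A$ and $\bar B$ in $\F_p^3/U$ have $p$ points each and form a factorisation of this plane. The set $\bar A$ contains $0$ and generates the plane, so it is not collinear. By Theorem \ref{RM} and Lemma \ref{dil}, $\bar B$ determines at most $p+1-(p+3)/2<(p+3)/2$ directions. So $\bar B$ is a line through $0$, and $B$ is a subgroup.

In any factorisation of $\F_p^3$, one factor has $1$ or $p$ elements. This gives the last statement.
\end{proof}

\begin{remark}
The proofs use in an essential way that the field is prime, for instance in Lemma \ref{bal}, in Theorem \ref{SVthm}, and in passing from a vertex to a cylinder. We make no claim about $PG(n,q)$ for non-prime $q$.
\end{remark}

Table 1 collects our results.

\begin{center}
\begin{tabular}{|p{5.2cm}|p{4.1cm}|l|}\hline
Hypothesis & Conclusion & Reference\\ \hline
smallest point set in $C^\bot$ & cylinder & Theorem \ref{alln}\\
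$p^{r+1}$ points, $0\pmod{p^r}$ on every hyperplane & cylinder with a vertex space of dimension $r-1$ & Theorem \ref{allr}\\
$p^2$ points in $AG(3,p)$, at least $p$ non-determined directions & $p$ parallel lines & Corollary \ref{weak}\\
$m\leq p$ points spanning $AG(n,p)$ & at least $n+(n-1)(m-1)/2$ directions & Theorem \ref{dir}\\
$\F_p^3=A\oplus B$, $0\in A\cap B$ & $A$ or $B$ lies in a proper subgroup & Theorem \ref{redei}\\ \hline
\end{tabular}

\vspace{0.3cm}

{\sl Table 1: Results, valid for every prime $p$}
\end{center}

\end{document}
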